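\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\ex}{\mathsf{ex}}
\DeclareMathOperator{\EX}{\mathsf{EX}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{The Tur\'an number of long even cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\ex(n,C_\ell)$ be the maximum number of edges in an $n$-vertex graph with no cycle of length exactly $\ell$. Ore determined this number for $\ell=n$, and in 1972 Woodall determined it for $n\le2\ell-3$. For even cycles we prove the following.
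\begin{enumerate}
\item If $k$ is large, $n\le k^2/5$, and $n-1=q(2k-2)+r$ with $0\le r<2k-2$, then
$\ex(n,C_{2k})=q\binom{2k-1}{2}+\binom{r+1}{2}$. We find all extremal graphs. The formula fails for $n=2k^2-2$.
\item There is an absolute constant $C$ such that $\ex(n,C_{2k})\le(k-1)n+Cn^{1+C/k}$ for all $n$ and all $k\ge2$. For $n\ge2k^2$ there is a lower bound of the same form.
\end{enumerate}
Consequently, once $k$ exceeds a constant multiple of $\log n/\log\log n$, the number of edges that forces a cycle of length exactly $2k$ is asymptotically the number that forces a cycle of length at least $2k$. This range is best possible up to the constant. Both results rest on a structure theorem for $C_{2k}$-free graphs.
\end{abstract}

\section{Introduction}

The \emph{Tur\'an number} $\ex(n,H)$ is the maximum number of edges in an $n$-vertex graph with no copy of $H$, and $\EX(n,H)$ is the family of graphs attaining it. For the Hamilton cycle, Ore \cite{Ore} showed that $\ex(n,C_n)=\binom{n-1}{2}+1$. Erd\H{o}s \cite{E62} refined this bound in terms of the minimum degree. Recently Liu, Ning, and Wang \cite{LNW} extended Erd\H{o}s's theorem to all the feasible parameters of Ai, Lei, Ning, and Shi \cite{ALNS}.

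There are two ways to pass from $C_n$ to shorter cycles. One may forbid all cycles of length at least $\ell$, or only the cycle of length $\ell$. The first problem is completely solved, and we state the answer for $\ell=2k$. Write $n-1=q(2k-2)+r$ with $0\le r<2k-2$, put $\gamma=k-\frac12$, and let
\begin{equation}\label{eq:f}
f_k(n)=q\binom{2k-1}{2}+\binom{r+1}{2}=\gamma(n-1)-\frac{r(2k-2-r)}2 .
\end{equation}
Let $\mathcal F_{n,k}$ be the family of connected graphs whose blocks are $q$ copies of $K_{2k-1}$ and, if $r>0$, one copy of $K_{r+1}$. These graphs have $n$ vertices and $f_k(n)$ edges. Note that
\begin{equation}\label{eq:fbounds}
\gamma n-k^2/2\le f_k(n)\le\gamma(n-1),
\end{equation}
with equality on the left when $r=k-1$.

\begin{theorem}[Erd\H{o}s and Gallai \cite{EG}; Woodall \cite{W76}; Kopylov \cite{Kop}]\label{thm:EG}
Let $G$ be a graph of order $n$ with no cycle of length at least $\ell$, where $\ell\ge3$.
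\begin{enumerate}
\item We have $e(G)\le(\ell-1)(n-1)/2$. If $\ell=2k$, then $e(G)\le f_k(n)$.
\item If $G$ is $2$-connected and $n\ge\ell\ge5$, then $e(G)\le\binom{\ell-a}{2}+a(n-\ell+a)$ for $a=2$ or for $a=\lfloor(\ell-1)/2\rfloor$.
\end{enumerate}
\end{theorem}

The second problem has the same answer when $\ell$ is larger than about $n/2$.

\begin{theorem}[Woodall \cite{W72}]\label{thm:Woodall}
If $\ell\le n\le2\ell-3$, then $\ex(n,C_\ell)=\binom{\ell-1}{2}+\binom{n-\ell+2}{2}$. If $\ell$ is odd and $n\ge2\ell-3$, then $\ex(n,C_\ell)=\lfloor n^2/4\rfloor$.
\end{theorem}

This settles odd cycles, whose extremal graphs were listed by F\"uredi and Gunderson \cite{FG}. Estimating $\ex(n,C_{2k})$, on the other hand, is a central open problem of extremal graph theory. Bondy and Simonovits \cite{BS} proved that $\ex(n,C_{2k})=O(kn^{1+1/k})$, and their bound was improved as follows.

\begin{theorem}[Verstra\"ete \cite{V}; Pikhurko \cite{Pik}]\label{thm:VP}
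For $k\ge2$, we have $\ex(n,C_{2k})\le8(k-1)n^{1+1/k}$ and $\ex(n,C_{2k})\le(k-1)n^{1+1/k}+16(k-1)n$.
\end{theorem}

Bukh and Jiang \cite{BJ} and He \cite{He} reduced the coefficient of $n^{1+1/k}$ when $n$ is very large in terms of $k$. When $k$ is linear in $n$, methods for dense graphs apply; see Gould, Haxell, and Scott \cite{GHS}. Between these two regimes, the bounds of Theorem~\ref{thm:VP} exceed $f_k(n)$ by at least a constant factor. To our knowledge, for large $k$ no exact formula was known beyond Woodall's range $n\le4k-3$.

All graphs are finite and simple unless stated otherwise. We write $|G|$, $e(G)$, and $\delta(G)$ for the order, size, and minimum degree of $G$, and $N(v)$ and $d(v)$ for the neighborhood and degree of a vertex $v$. The length of a path is its number of edges. Logarithms are natural.

Our first result extends Woodall's theorem from a linear to a quadratic range.

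\begin{theorem}\label{thm:exact}
There is $k_0$ such that, for all $k\ge k_0$ and $n\le k^2/5$,
\[
\ex(n,C_{2k})=f_k(n)\qquad\text{and}\qquad\EX(n,C_{2k})=\mathcal F_{n,k}.
\]
\end{theorem}

Our second result holds for all $n$ and $k$. In it, the factor $k$ multiplies only the linear term, and it does so with the correct constant.

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that, for all $k\ge2$ and $n\ge1$,
\[
\ex(n,C_{2k})\le(k-1)n+Cn^{1+C/k}.
\]
\end{theorem}

Both come from the following structure theorem. Its error terms are uniform in $G$ as $k\to\infty$.

\begin{theorem}\label{thm:structure}
Let $c=10^{-8}$, and let $G$ be a $C_{2k}$-free graph of order $n\le k^{ck}$.
\begin{enumerate}
\item One can destroy all cycles of length at least $2k$ in $G$ by deleting $O(kn/\log k)$ edges.
\item If $\delta(G)\ge k$, then all but $o(n)$ vertices of $G$ can be partitioned into sets $Q$ such that $(1-o(1))k\le|Q|\le5k/2$ and only $o(k^2)$ edges leave $Q$.
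\end{enumerate}
\end{theorem}

\begin{remark}
The range in Theorem~\ref{thm:exact} is optimal up to a factor of $10$; we do not determine its exact end. The graph $K_{k-1,n-k+1}$ shows that the degree condition in Theorem~\ref{thm:structure}(ii) cannot be lowered. Our constants $k_0$ and $C$ are very large, and for fixed $k$ and $n\to\infty$ we do not improve Theorem~\ref{thm:VP}.
\end{remark}

The closest method to ours is that of Keevash, Long, and Skokan \cite{KLS}, who determined the Ramsey number $r(C_\ell,K_n)$ for $\ell\ge C\log n/\log\log n$. From them we take the plan of finding small dense subgraphs by breadth-first search, turning these into ``hubs'' by dependent random choice, and using hubs to adjust cycle lengths. Their graphs have small independence number and split into disjoint hubs. Here the hubs may overlap heavily, and large unbalanced bipartite pieces must be handled. Our intermediate decomposition into components with small vertex covers is in the spirit of the hyperstability theorems of Pokrovskiy \cite{Pok} for trees and of Christoph, M\"uyesser, and Wigderson \cite{CMW} for long cycles.

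Section~\ref{sec:app} gives consequences of the main theorems, together with constructions showing their sharpness. In Section~\ref{sec:proofs} we collect the known results that we use, prove Theorem~\ref{thm:structure}, and then prove Theorems~\ref{thm:exact} and~\ref{thm:general}.

\section{Applications}\label{sec:app}

Theorems~\ref{thm:Woodall} and~\ref{thm:exact} determine $\ex(n,C_\ell)$ for all but $O(\sqrt n)$ values of $\ell$.

\begin{corollary}
Let $n$ be sufficiently large and $\sqrt{20n}\le\ell\le n$. Write $n-1=q(\ell-2)+r$ with $0\le r<\ell-2$. Then
\[
\ex(n,C_\ell)=
\begin{cases}
\lfloor n^2/4\rfloor&\text{if $\ell$ is odd and $n\ge2\ell-3$,}\\[1mm]
q\binom{\ell-1}{2}+\binom{r+1}{2}&\text{otherwise.}
\end{cases}
\]
\end{corollary}

The order of magnitude $\sqrt n$ cannot be improved.

\begin{proposition}
If $k\ge4$ and $n=2k^2-2$, then $\ex(n,C_{2k})>f_k(n)$.
\end{proposition}

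\begin{proof}
Replace each edge $uv$ of $C_{k+1}$ by a copy of $K_{2k-1}-uv$ on $u$, $v$, and $2k-3$ new vertices. The resulting graph has $n$ vertices. Each of its cycles either lies in one copy or has length at least $2(k+1)$. It has $(k+1)\binom{2k-1}{2}-(k+1)$ edges, whereas $f_k(n)=(k+1)\binom{2k-1}{2}-(2k-2)$.
\end{proof}

We next show that the second term in Theorem~\ref{thm:general} has the right form.

\begin{proposition}\label{prop:lower}
If $k\ge2$ and $n\ge2k^2$, then $\ex(n,C_{2k})\ge(k-1)n+\frac1{200}n^{1+1/(3k)}$.
\end{proposition}

\begin{proof}
Put $\Delta=\lfloor(n/2)^{1/(3k)}\rfloor$. By \eqref{eq:fbounds}, $f_k(n)\ge(k-1)n+n/4$, which suffices if $\Delta<3$. Let $\Delta\ge3$. We first find a $C_{2k}$-free graph $H$ with $|H|\le\Delta^{3k}$ and $e(H)\ge(k-1+\Delta/18)|H|$.

By a theorem of Erd\H{o}s and Sachs \cite{ES}, for every $d\ge3$ there is a $d$-regular graph $\Gamma_d$ of girth greater than $2k$ and order at most $2d^{2k}$. If $\Delta\ge4k$, take $H=\Gamma_\Delta$. Otherwise put $d=\min\{\Delta,2k-1\}\ge\Delta/3$. Take one copy of $K_{2k-1}$ for each vertex of $\Gamma_d$. For each edge of $\Gamma_d$, identify a vertex of one corresponding copy with a vertex of the other, using no vertex twice. The resulting graph $H$ is $C_{2k}$-free, and
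\[
e(H)=(k-1)(2k-1)|\Gamma_d|=(k-1)\bigl(|H|+d|\Gamma_d|/2\bigr)\ge(k-1+d/6)|H|.
\]

Now cover between $n/4$ and $n/2$ vertices by disjoint copies of $H$. On the remaining $n'\ge k^2$ vertices place a member of $\mathcal F_{n',k}$, which has at least $(k-1)n'$ edges. The total is at least $(k-1)n+\Delta n/72$.
\end{proof}

We can now locate, up to a constant factor, the length at which forbidding one even cycle becomes as restrictive as forbidding all longer cycles too.

\begin{corollary}
Let $C$ be as in Theorem~\ref{thm:general}, let $2\le k\le n/2$, and let $n\to\infty$.
\begin{enumerate}
\item If $k\ge\log n$, then $\ex(n,C_{2k})=f_k(n)+O(n)$.
\item If $k\ge2C\log n/\log\log n$, then $\ex(n,C_{2k})=(1+o(1))f_k(n)$.
\item If $k\le\log n/(4\log\log n)$, then $\ex(n,C_{2k})/f_k(n)\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:fbounds}, $f_k(n)=\Theta(kn)$. If Theorem~\ref{thm:exact} does not apply, then $k^2=O(n)$. Hence in all cases $0\le\ex(n,C_{2k})-f_k(n)=O(n^{1+C/k})$. This gives (i). It also gives (ii), where $n^{C/k}\le\sqrt{\log n}=o(k)$. In (iii) we have $n^{1/(3k)}\ge(\log n)^{4/3}$, and Proposition~\ref{prop:lower} applies.
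\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Besides Theorems~\ref{thm:EG} and~\ref{thm:VP} and the theorems of Menger and K\H{o}nig, we use the following results.

\begin{theorem}\label{thm:tools}
The following statements hold.
\begin{enumerate}
\item \textup{(Bondy \cite{Bon}; see also \cite[Chapter III]{Bol})} If $e(G)>|G|^2/4$ and $G$ has a cycle of length $m$, then $G$ has cycles of all lengths from $3$ to $m$.
\item \textup{(Williamson \cite{Wil})} If $\delta(G)\ge(|G|+2)/2$, then any two vertices of $G$ are joined by paths of all lengths from $2$ to $|G|-1$.
\item \textup{(Jackson \cite{Jac})} Let $k\ge2$. A bipartite graph with parts $X,Y$, where $|X|=k$, $|Y|\le2k-2$, and every vertex of $X$ has degree at least $k$, contains $C_{2k}$.
\item \textup{(Bondy and Simonovits \cite{BS}; Verstra\"ete \cite[Lemma 2]{V})} Let $H$ be a cycle with a chord, and let $(A,B)$ be a partition of $V(H)$ into nonempty sets. Unless $H$ is bipartite with parts $A$ and $B$, it has paths from $A$ to $B$ of all lengths from $1$ to $|H|-1$.
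\item \textup{(Dependent random choice \cite[Lemma 2.1]{FS})} Let $G$ have order $N$ and average degree $D$, and let $a,m,t$ be positive integers with $D^t/N^{t-1}-\binom N2(m/N)^t\ge a$. Then $G$ has $a$ vertices, any two of which have at least $m$ common neighbors.
\item \textup{(Haxell \cite{Hax})} If the vertices of a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.
\item \textup{(Moore bound; see \cite[Chapter III]{Bol})} A graph of order $m$ with no cycle of length at most $2R$ has at most $m^{1+1/R}+m$ edges.
\end{enumerate}
\end{theorem}

From now on $k$ is sufficiently large. Asymptotic notation refers to $k\to\infty$ and is uniform in everything else. Put
\[
\eps=\frac1{\log k},\qquad R=\Bigl\lfloor\frac k{2000}\Bigr\rfloor,\qquad
h=\lceil k^{0.95}\rceil,\qquad s=\lceil k^{0.15}\rceil,\qquad L=\lceil4k^{0.05}\rceil .
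\]
Throughout, $G$ is a $C_{2k}$-free graph of order $n\le k^{ck}$, and $\mu=n^{1/R}$. Thus $1\le\mu\le k^{0.0001}$.

The first lemma combines the breadth-first search argument of \cite{BS,V} with P\'osa's rotations; compare \cite[Sections 2 and 3]{KLS}.

\begin{lemma}\label{lem:layers}
Let $d\ge3$ be an integer, and let $H$ be a graph of average degree at least $16d|H|^{1/R}$.
\begin{enumerate}
\item The graph $H$ has a cycle whose length is between $2d$ and $2d+2R$.
\item If $H$ is $C_{2k}$-free, then it has a subgraph with fewer than $2k$ vertices and at least $d^2/2$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=|H|^{1/R}$. Pass to a connected bipartite subgraph of minimum degree at least $4d\theta$, and take a breadth-first search tree with layers $V_0,V_1,\dots$. Let $B_i=V_0\cup\dots\cup V_i$. There is $i<R$ with $|B_{i+1}|\le\theta|B_i|$. Then $B_{i+1}$ spans at least $2d\theta|B_i|\ge2d|B_{i+1}|$ edges. Hence, for some $j\le i$, the set $V_j\cup V_{j+1}$ is nonempty and spans at least $d|V_j\cup V_{j+1}|$ edges. It therefore contains a subgraph $F$ with $\delta(F)\ge d$.

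Among all longest paths $v_0\dots v_p$ of $F$ and all edges $v_0v_q$ of $F$, choose a pair with $q$ maximum. The cycle $Z=v_0\dots v_qv_0$ has a chord and has length at least $2d$. If $v_0v_a\in E(F)$, then $v_{a-1}\dots v_0v_a\dots v_p$ is also a longest path, so all $F$-neighbors of $v_{a-1}$ lie on $Z$. Thus $V(Z)$ spans at least $d^2/2$ edges.

Let $x\in V_{j-r}$ be the last common ancestor of the vertices of $V(Z)\cap V_j$, so that $1\le r<R$. Choose a child of $x$ with a descendant in $V(Z)\cap V_j$, and let $A$ be the set of all its descendants there, where a vertex counts as its own descendant. Then $A$ is a nonempty proper subset of $V(Z)\cap V_j$. By Theorem~\ref{thm:tools}(iv), for $1\le b<|Z|/2$ there is a path of length $2b$ in $F$ from $A$ to $V(Z)\setminus A$. Both its ends lie in $V_j$, and the tree closes it to a cycle of length $2b+2r$. Taking $b=d-1$ gives (i). If $|Z|\ge2k$, then $b=k-r$ gives $C_{2k}$, and (ii) follows.
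\end{proof}

\begin{definition}
A \emph{hub} is a bipartite subgraph $D$ of $G$ of order at most $2k$, with parts $X(D)$ and $Y(D)$, such that $|X(D)|\ge h$, any two vertices of $X(D)$ have at least $h$ common neighbors in $D$, and every vertex of $Y(D)$ has degree at least $s$ in $D$. A \emph{hinge} of $D$ is a path of length two in $D$ with both ends in $X(D)$. Two hubs are \emph{close} if they share at least $s$ vertices.
\end{definition}

Any two vertices of a hub are joined in it by a path of length at most four that avoids any given set of at most $s-2$ other vertices.

\begin{lemma}\label{lem:hub}
Every nonempty subgraph $H$ of $G$ with $e(H)\ge\eps k|H|/4$ contains a hub.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:layers}(ii) with $d=\lceil k^{0.9998}\rceil$. Keep at least half of the edges to make the subgraph bipartite, and pad it with isolated vertices to order $2k$. Its average degree is then at least $k^{0.9995}$. Theorem~\ref{thm:tools}(v), with $t=40$ and $a=m=2h$, gives a set $X$ of $2h$ vertices, any two of which have at least $2h$ common neighbors. This set lies in one part. Let $Y$ be the other part.

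As long as possible, delete from $Y$ a vertex with fewer than $s$ neighbors in $X$, or delete from $X$ one vertex of a pair with fewer than $h$ common neighbors in $Y$. A deletion from $Y$ affects fewer than $s^2$ pairs of the current set $X$. Each deletion from $X$ uses a new pair that has been affected more than $h$ times. So $X$ loses at most $2ks^2/h<h$ vertices, and we end with a hub.
\end{proof}

\begin{lemma}\label{lem:stretch}
Let $D_1,\dots,D_L$ be hubs, no two of which are close. Then $G$ has no even cycle $Z$ of length at most $2k$ that has at most $h/4$ vertices in each $D_i$ and contains $L$ edge-disjoint hinges, one of each $D_i$.
\end{lemma}

\begin{proof}
Suppose that $Z$ exists. At most $h/4+Ls\le h/3$ vertices of $D_i$ lie on $Z$ or in another $D_j$. Avoiding these, we can greedily replace the hinge of $D_i$ by a path in $D_i$ of length $2+2b$ with the same ends, for any $1\le b\le h/2$. Hence $Z$ can be lengthened by any even number up to $L(h-1)\ge2k$. This produces $C_{2k}$, a contradiction.
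\end{proof}

We now break $G$ into components with small vertex covers.

\begin{lemma}\label{lem:cover}
One can delete $O(\eps kn)$ edges from $G$ so that every component has a vertex cover of size at most $2kL$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be a maximal family of edge-disjoint hubs. Then $|\mathcal D|\le n^2$, and by Lemma~\ref{lem:hub} fewer than $\eps kn$ edges lie in no member of $\mathcal D$. Choose a maximal subfamily in which no two hubs are close, and call its members \emph{centers}. The \emph{piece} of a center $D$ is the union of all members of $\mathcal D$ close to $D$, including $D$ itself. Pieces with different centers are regarded as different. Every member of $\mathcal D$ lies in a piece.

\begin{claim}\label{cl:piece}
Let $P$ be a piece. There are signs $\sigma(P,v)\in\mathbb Z_2$, for $v\in V(P)$, with the following property. For distinct $u,v\in V(P)$ and any set $F$ of at most $s/3$ other vertices, $P-F$ has a $u$--$v$ path of length at most $12$ and of parity $\sigma(P,u)+\sigma(P,v)$ that contains a hinge of the center of $P$.
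\end{claim}

Let $D$ be the center. For $v\in V(P)$, fix a hub $D'\in\mathcal D$ that contains $v$ and is close to $D$. To each $w\in V(D)\cap V(D')$ assign the parity of the $v$--$w$ paths in $D'$, increased by one if $w\in Y(D)$. Let $\sigma(P,v)$ be a value assigned at least $s/2$ times. We can go from $v$ to a vertex $w$ of this value inside $D'$, and take one more step in $D$ if $w\in Y(D)$. This gives a path from $v$ to a vertex of $X(D)$, of length at most five and of parity $\sigma(P,v)$, which avoids any $s/3+10$ given other vertices. Choose such paths for $u$ and $v$, disjoint from each other and from $F$, and join their ends through an unused common neighbor in $D-F$. This proves the claim.

\medskip
Call two pieces \emph{linked} if they share at least $s$ vertices. A \emph{region} is the union of the pieces in one component of the resulting link graph.

\begin{claim}\label{cl:region}
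Every region $Q$ consists of fewer than $L$ pieces, and it has a set $U_Q$ of at most $2kL$ vertices such that $Q-U_Q$ contains no hub.
\end{claim}

Let $Q'$ be a union of at most $L$ pieces that form a connected subgraph of the link graph. By Claim~\ref{cl:piece}, any two vertices of $Q'$ are joined by a path of length at most $12L$ that avoids any $s/3$ given other vertices.

Suppose that $Q'$ contains hubs $D_1,\dots,D_L$, no two of which are close. Since $L^2=o(s)$, we can choose distinct ends in advance and then greedily find $3(L-1)$ disjoint paths of length at most $12L$, three from $X(D_i)$ to $X(D_{i+1})$ for each $i<L$. For each $i$, keep two of the three that have the same parity. Join the kept paths into one cycle, using one hinge in each of $D_1,D_L$ and two hinges in every other $D_i$. This cycle is even and has length $O(L^2)$, contrary to Lemma~\ref{lem:stretch}.

Applied to the centers, this shows that a region has fewer than $L$ pieces. Applied to the region itself, it then shows that a maximal family of vertex-disjoint hubs in $Q$ has fewer than $L$ members. Let $U_Q$ be the set of their vertices. This proves the claim.

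\begin{claim}\label{cl:degenerate}
Every nonempty family $\mathcal Q$ of regions has a member that shares at most $k^{0.8}$ vertices with the union of the other members.
\end{claim}

Suppose not. Let $\mathcal P$ be the set of pieces of these regions, so $|\mathcal P|\le L|\mathcal Q|$. Let $S$ be the set of vertices that lie in at least two of these regions. Let $I$ be the incidence graph between $\mathcal P$ and $V(G)$, in which the edge $Pv$ has sign $\sigma(P,v)$. A cycle is \emph{balanced} if its signs add up to zero. Every signed graph has a subgraph with at least half of its edges in which all cycles are balanced: label the nodes randomly from $\mathbb Z_2$, and keep the edges whose sign is the sum of the labels of their ends.

If $|S|\le k^{0.4}|\mathcal P|$, then $I[\mathcal P\cup S]$ has at least $k^{0.8}|\mathcal P|/L$ edges, so its average degree is at least $k^{0.2}$. If $|S|>k^{0.4}|\mathcal P|$, choose for each $v\in S$ two pieces that contain $v$ and belong to different regions. Each pair is chosen fewer than $s$ times. Keeping one vertex for each chosen pair gives a graph on $\mathcal P$ of average degree at least $k^{0.2}$ whose subdivision lies in $I$. Give each of its edges the sum of the two corresponding signs.

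In either case, pass to a balanced subgraph and apply Lemma~\ref{lem:layers}(i) with $d=L$, noting that $|I|^{1/R}\le\mu^3$. We obtain a balanced cycle of $I$ through at least $L$ and at most $3R$ pieces. Let
\[
Z=P_1v_1P_2v_2\dots P_mv_mP_1
\]
be a shortest balanced cycle of $I$ with $m\ge L$. Then $m\le3R$.

Let $T$ be a rooted tree in $I$ of depth at most two. Suppose that its leaves lie on $Z$ and that its other nodes, except possibly the root, do not. We show that $T$ has at most $5L$ leaves. As $Z$ is balanced, there is $\phi:V(Z)\to\mathbb Z_2$ such that each arc of $Z$ with ends $a,b$ has sign $\phi(a)+\phi(b)$. The \emph{type} of a leaf $a$ is $\phi(a)$ plus the sign of its path to the root. If there are more than $5L$ leaves, take $2L+6$ of one type. List them as $a_1,\dots,a_{2L+6}$ along $Z$, starting after the root if the root is on $Z$. The arc from $a_1$ to $a_{2L+1}$ and the path of $T$ between these leaves form a balanced cycle of length greater than $2L$. We have replaced at least six edges of $Z$ by at most four, contrary to the choice of $Z$.

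Choosing the root to be a vertex of $G$ or a piece, we obtain three facts.
\begin{enumerate}[label=(\alph*)]
\item Each vertex of $G$ lies in at most $5L$ of $P_1,\dots,P_m$.
\item Each $P_i$ contains at most $5L$ of $v_1,\dots,v_m$.
\item Each $P_i$ meets at most $5L$ other pieces $P_j$ outside $\{v_1,\dots,v_m\}$.
\end{enumerate}
Put $v_0=v_m$. By (b), each $P_i$ has $\lfloor s/40\rfloor$ internally disjoint $v_{i-1}$--$v_i$ paths as in Claim~\ref{cl:piece} that avoid all other $v_j$. By (a), each of these paths shares an inner vertex with at most $55L$ of the paths chosen for other indices. Theorem~\ref{thm:tools}(vi) therefore selects one path for each $i$ so that together they form a cycle of $G$. This cycle is even because $Z$ is balanced, and its length is at most $36R<2k$. By (b) and (c), it has $O(L)$ vertices in each $P_i$. It contains edge-disjoint hinges of $m\ge L$ centers, contrary to Lemma~\ref{lem:stretch}. This proves the claim.

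\medskip
By Claim~\ref{cl:degenerate}, the regions can be ordered as $Q_1,Q_2,\dots$ so that each shares at most $k^{0.8}$ vertices with the union of the later ones. Let $V_i$ be the set of vertices of $Q_i$ that lie in no later region. The sets $V_i$ are disjoint. Since $|Q_i|\ge h$, we have $|Q_i|\le2|V_i|$. Keep those edges of $Q_i$ that lie inside $V_i$ and meet $U_{Q_i}$, and delete all other edges of $G$. By Lemma~\ref{lem:hub}, we delete at most $\eps kn+\sum_i(k^{0.8}+\eps k)|Q_i|=O(\eps kn)$ edges.
\end{proof}

The next lemma contains Theorem~\ref{thm:structure}(i).

\begin{lemma}\label{lem:decomp}
The graph $G$ has a spanning subgraph $G'$ with $e(G)-e(G')=O(\eps kn)$ such that $G'$ has no cycle of length at least $2k$, and every component of $G'$ with an edge is $\lceil\sqrt k/2\rceil$-connected.
\end{lemma}

\begin{proof}
Let $H$ be a component given by Lemma~\ref{lem:cover}, with a vertex cover $U$ of size at most $2kL$. It suffices to treat $H$ at a cost of $O(\eps k|H|)$ edges. Vertices that we delete become isolated vertices of $G'$.

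Choose $S\subseteq U$ by taking each vertex independently with probability $k^{-0.99}$. Call a vertex \emph{good} if it has at least three $H$-neighbors in $S$. A vertex with at least $\eps k$ neighbors in $U$ is good with probability at least $1-k^{-2}$. Since $U$ is a cover, at most $\eps k|H|$ edges have no such end. Also $e(H)\le2kL|H|$. By Markov's inequality, we may fix $S$ so that $|S|\le k^{0.07}$ and at most $2\eps k|H|$ edges have no good end. Delete these edges and the vertices of $S$. Then repeatedly delete vertices of degree less than $\eps k$.

Next, while some component has a separating set of fewer than $\sqrt k$ vertices, delete that set. As long as this step has removed at most $\eps k/2$ vertices, the minimum degree is at least $\eps k/2$. Each component then has at least $\eps k/2$ vertices in $U$, so there are at most $4L/\eps$ components. Each deletion increases the number of components. Hence the step ends after removing at most $4L\sqrt k/\eps=o(\eps k)$ vertices, each incident with fewer than $|H|$ edges.

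Let $K$ be a remaining component, and let $|F|<\sqrt k$. Then $K-F$ is connected. In $K-F$, every vertex is equal or adjacent to a vertex with at least $\eps k/3$ neighbors in $U$. The balls of radius two about every fifth vertex of a shortest path are disjoint. So $K-F$ has diameter $O(L/\eps)$, which is at most $k^{0.06}$.

By Lemma~\ref{lem:hub}, $K$ contains a hub. It therefore contains a copy of $K_m$ with every edge subdivided once, where $m=\lceil k^{0.08}\rceil$. Reserve the vertices of this copy, and consider the vertices $z\in S$ in turn. If $z$ has an unreserved $H$-neighbor in $K$, join that neighbor to a branch vertex not used before, by a path in $K$ of length at most $k^{0.06}$ that avoids all other reserved vertices. Reserve this path, and let $\lambda(z)$ be its length plus one. In total we reserve fewer than $\sqrt k/2$ vertices. Deleting them leaves a $\lceil\sqrt k/2\rceil$-connected graph $K'$, at a cost of at most $\sqrt k|K|$ edges. It remains to show that $K'$ has no cycle of length at least $2k$.

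The number $\lambda(z)$ is defined for every $z\in S$ with an $H$-neighbor in $K'$. So each good vertex $v$ of $K'$ has two neighbors $z\in S$ whose values $\lambda(z)$ have the same parity, say $\pi(v)$. Any two branch vertices are joined in the subdivided clique by paths of lengths $2,4,\dots,2m-2$. Consequently, any two good vertices $u,v$ of $K'$ are joined in $G$ by paths with no inner vertex in $K'$, of all lengths in $[m,2m]$ that have parity $\pi(u)+\pi(v)$.

Suppose that $K'$ has a cycle of length at least $2k$, and list its vertices periodically as $(u_i)_{i\in\mathbb Z}$. Call $i$ good if $u_i$ is good, and give it the color $i+\pi(u_i)\pmod2$. Among any two consecutive integers at least one is good. Good integers $i,j$ with $2k-2m\le j-i\le2k-m$ have different colors, since otherwise the path $u_i\dots u_j$ closes to a $C_{2k}$. But for any two successive good integers, there is one good $i$ that is in this relation to both. So all good integers have the same color, a contradiction.
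\end{proof}

We turn to graphs with $\delta(G)\ge k$. Fix $G'$ as in Lemma~\ref{lem:decomp}. A \emph{cluster} is the vertex set $Q$ of a component of $G'$ such that
\begin{equation}\label{eq:cluster}
\sum_{v\in Q}\bigl(d_G(v)-d_{G'}(v)\bigr)\le\sqrt\eps\,k|Q|.
\end{equation}
The clusters cover all but $O(\sqrt\eps\,n)$ vertices. Each has at least $(1-o(1))k$ vertices, so there are at most $2n/k$ of them. Below, neighborhoods and degrees refer to $G$ unless stated otherwise.

\begin{definition}\label{def:ports}
Let $Q$ be a cluster and $A\subseteq Q$. A vertex of $G$ is \emph{attached} to $Q$ if it has at least $k/10$ neighbors in $A$. We call $A$ an \emph{anchor} of $Q$ if the following holds: for any two attached vertices, any set $F$ of at most $k/50$ other vertices, and any even $j$ with $4\le j\le3k/2$, the two vertices are joined by a path of length $j$ with all inner vertices in $Q\setminus F$.

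A \emph{system of ports} of an anchored cluster is a family of triples $(v_i,w_i,M_i)$ such that the $v_i$ are distinct attached vertices, $w_i\in N(v_i)$, the sets $M_i\subseteq N(w_i)\setminus\{v_i\}$ are pairwise disjoint, and $|M_i|\ge d(w_i)/2$.
\end{definition}

\begin{lemma}\label{lem:ports}
Let $\delta(G)\ge k$. Suppose that some of the clusters are each given an anchor and a system of ports. Then the total number of ports is at most $200\mu n/k$.
\end{lemma}

\begin{proof}
Let $m\le2n/k$ be the number of anchored clusters. Let $\mathcal T$ be a family of vertex-disjoint rooted trees in $G$ of depth at most two. A tree \emph{touches} an anchored cluster if it has a vertex at depth zero or two that is attached to the cluster.

\begin{claim}\label{cl:touch}
There are at most $|\mathcal T|+2\mu m$ touching pairs.
\end{claim}

Suppose that the bipartite graph of touching pairs has a cycle through $j$ clusters, where $2\le j\le2R$. In each tree on this cycle, join the two relevant attached vertices by a path, which has length $0$, $2$, or $4$. These paths have at most $5j\le k/200$ vertices in total. Using the anchors, connect them through the $j$ clusters by paths of length four. As the clusters are disjoint, we obtain an even cycle of length at most $8j<2k$. Taking longer paths in two of the clusters gives $C_{2k}$, a contradiction.

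Now form a multigraph on the $m$ clusters by adding, for each $T\in\mathcal T$, a spanning tree on the clusters that $T$ touches. A cycle of length $j\ge2$ in this multigraph yields a cycle of touching pairs through at most $j$ clusters. So the multigraph is simple and has girth greater than $2R$. By Theorem~\ref{thm:tools}(vii), it has at most $2\mu m$ edges. This proves the claim.

\medskip
First let $\mathcal T$ consist of the single vertices attached to at least two clusters. There are at least $2|\mathcal T|$ touching pairs, and hence at most $4\mu m$ by Claim~\ref{cl:touch}. Discard the at most $4\mu m$ ports $(v,w,M)$ in which $v$ is such a vertex. The remaining ports have distinct first vertices.

Next, independently make each vertex of $G$ a root with probability $1/k$, a middle vertex with probability $1/3$, a leaf with probability $1/3$, and unused otherwise. Each middle vertex with a neighboring root chooses one such root uniformly as its parent. For each remaining port $(v,w,M)$, if $v$ is a leaf and $w$ is a middle vertex with a parent, make $w$ the parent of $v$. This defines a family $\mathcal T$ of expected size $n/k$.

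Call the port \emph{successful} if $v$ has the parent $w$ and the parent of $w$ lies in $M$. Given the roles of $v$ and $w$, the other $d(w)-1\ge k-1$ neighbors of $w$ are symmetric. Hence the probability of success is at least
\[
\frac19\Bigl(1-\bigl(1-\tfrac1k\bigr)^{k-1}\Bigr)\frac{|M|}{d(w)-1}\ge\frac1{36}.
\]
The sets $M$ of one cluster are disjoint, so different successful ports give different touching pairs. Taking expectations in Claim~\ref{cl:touch}, we see that the total number of ports is at most $4\mu m+36(n/k+2\mu m)\le200\mu n/k$.
\end{proof}

\begin{lemma}\label{lem:large}
Let $\delta(G)\ge k$. Every cluster $Q$ with $|Q|>5k/2$ has an anchor and a system of at least $|Q|/6$ ports.
\end{lemma}

\begin{proof}
Put $K=G'[Q]$, and let $Z$ be a longest cycle of $K$, so $|Z|<2k$. Suppose that $K-V(Z)$ has a cycle $Z'$ of length at least $20\sqrt k$. By Menger's theorem, there are at least $\sqrt k/2$ disjoint $Z$--$Z'$ paths in $K$. Two of them end within distance $4\sqrt k$ along $Z$, and together with the longer arc of $Z'$ they lengthen $Z$. So there is no such $Z'$, and Theorem~\ref{thm:EG}(i) gives $e(K-V(Z))\le10\sqrt k|Q|$.

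At least $|Q|/5$ vertices of $Q$ lie outside $Z$. By \eqref{eq:cluster}, one of them has at least $(1-o(1))k$ neighbors on $Z$ in $K$. Let $N^+$ be the set of successors of these neighbors along $Z$. Since $Z$ is longest, $N^+$ is independent in $K$, and no vertex outside $Z$ has two $K$-neighbors in $N^+$. Thus $A'=V(Z)\setminus N^+$ satisfies
\[
|A'|\le(1+o(1))k\qquad\text{and}\qquad e(K-A')=O(\sqrt k|Q|).
\]
By \eqref{eq:cluster} and $\delta(G)\ge k$, there is a set $B\subseteq Q\setminus A'$ with $|B|\ge(1-o(1))|Q|-k$ in which every vertex has at least $(1-o(1))k$ neighbors in $A'$.

Fix $B_0\subseteq B$ of size $\lceil1.2k\rceil$. Only $o(k^2)$ pairs between $A'$ and $B_0$ are nonadjacent. So there is $A\subseteq A'$ with $|A'\setminus A|=o(k)$ in which every vertex is adjacent to all but $o(k)$ vertices of $B_0$. We have $|A|=(1+o(1))k$. Building paths greedily between $A$ and $B_0$ shows that $A$ is an anchor. Every vertex of $B$ is attached.

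An \emph{ear} is a path in $G-A$ of length between one and four whose two ends are attached.

\begin{claim}
There are fewer than $k/200$ pairwise disjoint ears.
\end{claim}

Otherwise at least $k/800$ disjoint ears have the same length. Choose an even number of them with total length $2b$, where $k/2000\le b\le k/2000+4$. Give their ends distinct neighbors in $A$. Extend these neighbors to a set of $k-b$ vertices of $A$, and order this set cyclically so that the two neighbors of each ear are consecutive. Join these pairs through their ears, and join all other consecutive pairs through distinct vertices of $B_0$ outside the chosen ears. The resulting cycle has length $2(k-b)+2b=2k$. This proves the claim.

\medskip
Let $T$ be the vertex set of a maximal family of disjoint ears, and put $S=A'\cup T$. Then $|T|\le k/40$ and $|S|\le2k-2$. By Theorem~\ref{thm:tools}(iii), fewer than $k$ vertices outside $S$ have all their neighbors in $S$. Hence at least $|B|-|T|-k\ge|Q|/6$ vertices $v\in B\setminus T$ have a neighbor $w_v\notin S$.

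The vertex $w_v$ is not attached, since otherwise $vw_v$ would be an ear disjoint from $T$. So it has at most $k/5$ neighbors in $S\cup\{v\}$, and $M_v=N(w_v)\setminus(S\cup\{v\})$ has size at least $d(w_v)/2$. Let $u\ne v$ be two of these vertices. If $w_u=w_v$, then $uw_vv$ is an ear disjoint from $T$. If $w_u\ne w_v$ and $x\in M_u\cap M_v$, then $uw_uxw_vv$ is such an ear. Both are impossible, so the triples $(v,w_v,M_v)$ form a system of ports.
\end{proof}

We are ready to prove the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Part (i) is contained in Lemma~\ref{lem:decomp}. For (ii), Lemmas~\ref{lem:ports} and~\ref{lem:large} show that the clusters of size greater than $5k/2$ cover at most $1200\mu n/k=o(n)$ vertices. By \eqref{eq:cluster}, the other clusters are the required sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
If a graph of order $n$ has blocks of orders $b_1,b_2,\dots$, then $\sum_i(b_i-1)\le n-1$, with equality exactly when the graph is connected. By convexity, a graph all of whose blocks have order less than $2k$ has at most $f_k(n)$ edges, with equality exactly for the members of $\mathcal F_{n,k}$. For an arbitrary graph, replacing each block by a member of $\mathcal F_{b_i,k}$ then shows that $\sum_if_k(b_i)\le f_k(n)$.

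It therefore suffices to rule out a $C_{2k}$-free graph $G$ of order $n\le k^2/5$ that has $e(G)\ge f_k(n)$ and has a block of order at least $2k$. Take such a graph with $n$ minimum. Every $C_{2k}$-free graph of order $n'<n$ has at most $f_k(n')$ edges, and strictly fewer if it has a block of order at least $2k$. Summing over the blocks shows that $G$ is $2$-connected.

\begin{claim}\label{cl:core}
The graph $G$ has an induced subgraph $K$ with $\delta(K)\ge k$, $|K|\ge3k-1$, and $e(K)\ge\gamma|K|-k^2/2$.
\end{claim}

Suppose first that $n\le3k-2$. Then $f_k(n)$ exceeds the bound of Theorem~\ref{thm:EG}(ii) for $\ell=2k$, by at least $2k-5$ when $a=2$ and by at least $(n-k)/2-1$ when $a=k-1$. So $G$ has a cycle of length at least $2k$. By \eqref{eq:fbounds}, we also have $e(G)>n^2/4$. Theorem~\ref{thm:tools}(i) now gives $C_{2k}$. Thus $n\ge3k-1$.

Repeatedly delete a vertex of degree at most $k-1$. If we reach $3k-2$ vertices, then, as $f_k(3k-2)=\gamma(3k-2)-k^2/2$,
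\[
e(G)\le f_k(3k-2)+(k-1)(n-3k+2)<\gamma n-k^2/2\le f_k(n),
\]
a contradiction. So the process stops earlier. Each step removes fewer than $\gamma$ edges, and the claim follows.

\medskip
Every $C_{2k}$-free graph of order $n'<n$ has at most $\gamma n'$ edges. Hence, in each of $G$ and $K$,
\begin{equation}\label{eq:meet}
\text{every vertex set $X$ meets at least $\gamma|X|-k^2/2$ edges.}
\end{equation}

\begin{claim}\label{cl:two}
There are disjoint subgraphs $H_1,H_2$ of $G$ with $|H_1|\ge1.6k$, $|H_2|\ge0.9k$, and $\delta(H_i)\ge(|H_i|+2)/2$ for $i=1,2$.
\end{claim}

Apply Theorem~\ref{thm:structure}(ii) to $K$. As $|K|\ge3k-1$, it gives at least two sets $Q_1,Q_2$. Put $x_i=|Q_i|/k$ and $y_i=e(K[Q_i])/k^2$, so that $1-o(1)\le x_i\le2.5$. Applying \eqref{eq:meet} to $Q_1$, $Q_2$, and $Q_1\cup Q_2$, we obtain
\[
y_i\ge x_i-\tfrac12-o(1)\qquad\text{and}\qquad y_1+y_2\ge x_1+x_2-\tfrac12-o(1).
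\]
We may therefore assume that $y_1\ge x_1-\frac14-o(1)$. Since $y_1\le x_1^2/2$, it follows that $x_1\ge1.7$.

Starting from $K[Q_i]$, repeatedly delete a vertex of degree at most $(j+1)/2$, where $j$ is the current order. Let $H_i$ be the graph that remains. Counting edges gives $e(K[Q_i])\le(|H_i|^2+|Q_i|^2)/4+O(k)$, that is, $|H_i|^2/k^2\ge4y_i-x_i^2-o(1)$. The right side is at least $2.75-o(1)$ for $i=1$ and at least $1-o(1)$ for $i=2$. This proves the claim.

\medskip
As $G$ is $2$-connected, there are two disjoint paths $p_0p_1\dots$ and $q_0q_1\dots$ from $V(H_1)$ to $V(H_2)$. Choose them with minimum total length $\lambda$, and let $Y$ be the set of their vertices. They have no inner vertices in $H_1\cup H_2$. By Theorem~\ref{thm:tools}(ii), $G$ has cycles of all lengths from $\lambda+4$ to $\lambda+|H_1|+|H_2|-2$. Hence $\lambda\ge2k-3$, and $|Y|\ge2k-1$.

By minimality, both paths are induced, and a vertex outside $Y$ has at most three neighbors on each. Moreover, there are no two edges $p_iq_j$ and $p_{i+b}q_{j-b}$ with $b\ge2$, since exchanging the tails of the paths along these edges would reduce $\lambda$. So there are at most two edges $p_iq_j$ for each value of $i+j$. It follows that $Y$ meets at most $6n+3|Y|$ edges. By \eqref{eq:meet},
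\[
6n\ge(\gamma-3)(2k-1)-k^2/2=\tfrac32k^2-O(k).
\]
This contradicts $n\le k^2/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For bounded $k$, the result follows from Theorem~\ref{thm:VP}. The same is true if $n>k^{ck}$, since then $k<n^{1/(ck)}$. So it suffices to show that $e(G)<(k-1+400\mu)n$ under our standing assumptions.

Let $G$ be a counterexample of minimum order. Since $n^{1/R}$ increases with $n$,
\begin{equation}\label{eq:dense}
\text{every vertex set $X$ meets at least $(k-1+400\mu)|X|$ edges.}
\end{equation}
In particular, $\delta(G)\ge k$. By the proof of Theorem~\ref{thm:structure}, there are at least $n/(3k)$ clusters of size at most $5k/2$. We show that each such cluster $Q$ has an anchor and at least $800\mu$ ports. This will contradict Lemma~\ref{lem:ports}.

By \eqref{eq:cluster}, \eqref{eq:dense}, and Theorem~\ref{thm:EG}(i),
\[
k|Q|-o(k^2)\le e(G'[Q])\le f_k(|Q|).
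\]
Since $(1-o(1))k\le|Q|\le5k/2$, formula \eqref{eq:f} forces $|Q|=(2+o(1))k$. Thus only $o(k^2)$ pairs in $Q$ are nonadjacent. Choose $A\subseteq Q$ with $|A|=(2+o(1))k$ and $\delta(G[A])\ge|A|-o(k)$. Then $A$ is an anchor. Let $A^+\supseteq A$ be the set of attached vertices.

\begin{claim}\label{cl:forest}
Let $F$ be a union of disjoint paths, possibly single vertices, with $|F|\le k/100$ and with all ends in $A^+$. Then $|A\cup V(F)|\le2k-1$.
\end{claim}

Suppose not. We may assume that $F$ is nonempty. Extend each path at both ends by new vertices of $A$, and then join the paths into one through new common neighbors in $A$. The resulting path has at most $k/25$ vertices. Choose further vertices of $A$ to bring the total to exactly $2k$. Theorem~\ref{thm:tools}(ii), applied to these vertices and the two ends of the path, completes a $C_{2k}$. This proves the claim.

\medskip
By Claim~\ref{cl:forest}, $|A^+|=2k-1-t$ with $0\le t=o(k)$. Every vertex outside $A^+$ has at most $k/10+o(k)$ neighbors in $A^+$. Let $v_1w_1,\dots,v_\nu w_\nu$ be a maximum matching between $A^+$ and its complement, with $v_i\in A^+$.

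\begin{claim}
The cluster $Q$ has a system of at least $\nu-t$ ports.
\end{claim}

Take a maximal family of disjoint paths of the form $v_iw_ixw_jv_j$ with $x\notin A^+$, and let $T$ be the set of their inner vertices. If $|T|>t$, then $\lceil(t+1)/3\rceil$ of these paths, together with the remaining vertices of $A^+\setminus A$, contradict Claim~\ref{cl:forest}. So at least $\nu-t$ indices $i$ have $w_i\notin T$. For these indices, put $M_i=N(w_i)\setminus(A^+\cup T)$. Then $|M_i|\ge d(w_i)/2$, and the sets $M_i$ are pairwise disjoint by the maximality of the family. This proves the claim.

\begin{claim}
We have $\nu-t\ge800\mu$.
\end{claim}

This is clear if $\nu\ge k/2$, so let $\nu<k/2$. By K\H{o}nig's theorem, some $\nu$ vertices cover all edges leaving $A^+$. Suppose that $a$ of them lie in $A^+$, and let $X$ be the rest of $A^+$. Then $|X|=2k-1-t-a\ge1.4k$. Each of the other $\nu-a$ cover vertices has at most $|X|/2$ neighbors in $X$. Hence the number of edges meeting $X$ is at most
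\[
\binom{|X|}2+a|X|+(\nu-a)\frac{|X|}2=\Bigl(k-1+\frac{\nu-t}2\Bigr)|X|.
\]
Comparison with \eqref{eq:dense} proves the claim, and with it the theorem.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ALNS} J. Ai, H. Lei, B. Ning, and Y. Shi, Graph operations and a unified method for Tur\'an-type problems on paths, cycles, and matchings, \emph{Canad. J. Math.} (2025).
\bibitem{Bol} B. Bollob\'as, \emph{Extremal Graph Theory}, Academic Press, 1978.
\bibitem{Bon} J. A. Bondy, Large cycles in graphs, \emph{Discrete Math.} 1 (1971), 121--132.
\bibitem{BS} J. A. Bondy and M. Simonovits, Cycles of even length in graphs, \emph{J. Combin. Theory Ser. B} 16 (1974), 97--105.
\bibitem{BJ} B. Bukh and Z. Jiang, A bound on the number of edges in graphs without an even cycle, \emph{Combin. Probab. Comput.} 26 (2017), 1--15.
\bibitem{CMW} M. Christoph, A. M\"uyesser, and Y. Wigderson, Robustness and hyperstability for the Erd\H{o}s--Gallai theorem, arXiv:2607.02483.
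\bibitem{E62} P. Erd\H{o}s, Remarks on a paper of P\'osa, \emph{Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.} 7 (1962), 227--229.
\bibitem{EG} P. Erd\H{o}s and T. Gallai, On maximal paths and circuits of graphs, \emph{Acta Math. Acad. Sci. Hungar.} 10 (1959), 337--356.
\bibitem{ES} P. Erd\H{o}s and H. Sachs, Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl, \emph{Wiss. Z. Univ. Halle-Wittenberg Math.-Natur. Reihe} 12 (1963), 251--257.
\bibitem{FS} J. Fox and B. Sudakov, Dependent random choice, \emph{Random Structures Algorithms} 38 (2011), 68--99.
\bibitem{FG} Z. F\"uredi and D. S. Gunderson, Extremal numbers for odd cycles, \emph{Combin. Probab. Comput.} 24 (2015), 641--645.
\bibitem{GHS} R. J. Gould, P. E. Haxell, and A. D. Scott, A note on cycle lengths in graphs, \emph{Graphs Combin.} 18 (2002), 491--498.
\bibitem{Hax} P. E. Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} 10 (2001), 345--347.
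\bibitem{He} Z. He, A new upper bound on the Tur\'an number of even cycles, \emph{Electron. J. Combin.} 28 (2021), P2.41.
\bibitem{Jac} B. Jackson, Cycles in bipartite graphs, \emph{J. Combin. Theory Ser. B} 30 (1981), 332--342.
\bibitem{KLS} P. Keevash, E. Long, and J. Skokan, Cycle-complete Ramsey numbers, \emph{Int. Math. Res. Not.} (2021); arXiv:1807.06376.
\bibitem{Kop} G. N. Kopylov, Maximal paths and cycles in a graph, \emph{Dokl. Akad. Nauk SSSR} 234 (1977), 19--21.
\bibitem{LNW} X. Liu, B. Ning, and T. Wang, Extensions of Erd\H{o}s's 1962 theorem on non-Hamiltonian graphs, arXiv:2604.01068.
\bibitem{Ore} O. Ore, Arc coverings of graphs, \emph{Ann. Mat. Pura Appl.} 55 (1961), 315--321.
\bibitem{Pik} O. Pikhurko, A note on the Tur\'an function of even cycles, \emph{Proc. Amer. Math. Soc.} 140 (2012), 3687--3692.
\bibitem{Pok} A. Pokrovskiy, Hyperstability in the Erd\H{o}s--S\'os conjecture, preprint, 2024.
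\bibitem{V} J. Verstra\"ete, On arithmetic progressions of cycle lengths in graphs, \emph{Combin. Probab. Comput.} 9 (2000), 369--373.
\bibitem{Wil} J. E. Williamson, Panconnected graphs II, \emph{Period. Math. Hungar.} 8 (1977), 105--116.
\bibitem{W72} D. R. Woodall, Sufficient conditions for circuits in graphs, \emph{Proc. London Math. Soc.} 24 (1972), 739--755.
\bibitem{W76} D. R. Woodall, Maximal circuits of graphs I, \emph{Acta Math. Acad. Sci. Hungar.} 28 (1976), 77--80.
\end{thebibliography}

\end{document}
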